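\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hf}{\hat f}
\newcommand{\ninf}[1]{\|#1\|_\infty}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sign}{sign}

\title{Deterministic parallel minimization of submodular functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that approximate submodular minimization can be parallelized without randomness. For all fixed $\eps,\delta>0$, a deterministic algorithm minimizes any submodular $f:2^{[n]}\to[0,1]$ to within additive error $\eps$, using polynomially many value queries in $O(n^\delta)$ adaptive rounds. With $n^{\poly(\log\log n)}$ queries, the number of rounds is polylogarithmic. A second deterministic algorithm takes $O(\eps^{-2-\delta}\log n)$ rounds and makes a number of queries quasi-polynomial in $n/\eps$. It minimizes integer-valued functions of range $M$ exactly in $O(M^{2+\delta}\log n)$ rounds.

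We also prove that $\Omega\big(\log n/(\eps\log(\eps^{-1}\log n))\big)$ rounds are necessary for small $\eps\ge n^{-1/5}$, even with randomness. Thus the dependence on $n$ is neither polynomial nor removable, which answers a question of Chakrabarty, Chen and Khanna.

The algorithms perturb the Lov\'asz extension by Gaussian noise of logarithmic dimension, following the recent construction of universal sets by Adamczyk, Ueltzen and Vondr\'ak. A single perturbation of this kind is crude. We show that a sequence of them, at decreasing scales, makes the extension easy to minimize.
\end{abstract}

\section{Introduction}

Minimizing a submodular function\footnote{Submodularity means that $f(A)+f(B)\ge f(A\cup B)+f(A\cap B)$ for all $A,B$. For a function on $\R^n$, union and intersection are replaced by the coordinate-wise maximum and minimum.} is a common generalization of minimum cut and matroid intersection. Gr\"otschel, Lov\'asz and Schrijver \cite{GLS81} showed that polynomially many value queries suffice. The classical algorithms are sequential: they choose each small batch of queries after seeing the previous answers. The \emph{adaptivity} of an algorithm is the number of such batches, or \emph{rounds}. Cutting-plane methods need only $\tilde O(n)$ rounds; see \cite{Jiang22}.

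Lower bounds on adaptivity began with Balkanski and Singer \cite{BS20}, who proved that exact minimization takes $\Omega(\log n/\log\log n)$ rounds. Chakrabarty, Chen and Khanna \cite{CCK21} raised this to $\tilde\Omega(n^{1/3})$, and Chakrabarty, Graur, Jiang and Sidford \cite{CGJS22} obtained $\tilde\Omega(n)$ for functions of exponentially large range.

These bounds leave room for approximation. Call $S$ an \emph{$\eps$-minimizer} of $f:2^{[n]}\to[0,1]$ if $f(S)\le\min f+\eps$. Finding one takes $\tilde\Omega(1/\eps)$ rounds \cite{CCK21}. The authors of that bound asked whether it can be made polynomial in $n$, or whether some efficient algorithm uses a number of rounds independent of $n$. The best published algorithm, from \cite{CGJS23}, takes $\tilde O(n^{1/3}\eps^{-2/3})$ rounds. It convolves the Lov\'asz extension with a Gaussian and estimates gradients by sampling, so it is randomized.

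Less is known without randomness. An integer-valued function bounded by $M$ can be minimized in two rounds with $n^{O(M)}$ queries \cite{CGJS23}, and a function with a $k$-sparse minimizer can be minimized approximately in $\tilde O(\poly(k))$ rounds \cite{GJS23}. For general functions we know of no deterministic algorithm with polynomially many queries and $n^{1-\Omega(1)}$ rounds, even for a fixed small $\eps$. This leads to the following question.

\medskip
\emph{Can a deterministic algorithm find an $\eps$-minimizer of every bounded submodular function, with polynomially many queries, in a number of rounds polynomially smaller than $n$?}
\medskip

The usual non-uniform derandomization fixes one random sample that works for all inputs. That is problematic here: there are doubly exponentially many submodular functions, and empirical averages do not converge uniformly over them \cite{AUV26}. In the same paper, however, Adamczyk, Ueltzen and Vondr\'ak found a structured replacement for a uniformly random set. They round near-orthogonal vectors in dimension $O(\log n)$ by a random hyperplane, and analyze the result by a comparison theorem for Gaussians. Their application is one-round \emph{maximization}. We adapt their idea to minimization.

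\subsection{Our results}

Throughout, $n\ge2$ and $\eps\in(0,\frac12)$. As usual in the study of adaptivity, we count queries and rounds, and all other computation is free. Our first result answers the question above affirmatively.

\begin{theorem}\label{thm:main}
For every integer $j\ge1$, there is a deterministic algorithm that finds an $\eps$-minimizer of any submodular $f:2^{[n]}\to[0,1]$ using
$$2^{O(j)}\,n^{2^{-j}}\,\eps^{-3}\log(1/\eps)\ \text{ rounds}\qquad\text{and}\qquad n^{O((j/\eps)^6)}\ \text{ queries}.$$
\end{theorem}

{\em Remark:} Fix $\eps$. A constant $j$ gives polynomially many queries and $O(n^\delta)$ rounds, for any desired $\delta>0$. Taking $j$ of order $\log\log n$ gives polylogarithmically many rounds and $n^{O((\log\log n)^6)}$ queries.

\medskip
The query bound in Theorem~\ref{thm:main} is exponential in $\poly(1/\eps)$. The next result stays quasi-polynomial even for polynomially small $\eps$.

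\begin{theorem}\label{thm:small-error}
For every fixed $\delta\in(0,1)$, there is a deterministic algorithm that finds an $\eps$-minimizer of any submodular $f:2^{[n]}\to[0,1]$ using
$$O(\eps^{-2-\delta}\log n)\ \text{ rounds}\qquad\text{and}\qquad \exp\!\big(O\big((\log n)^{4+8/\delta}\log^2(2/\eps)\big)\big)\ \text{ queries}.$$
\end{theorem}

For small fixed $\eps$, this number of rounds is optimal up to a factor $O(\log\log n)$. More generally, the costs in $n$ and in $\eps$ multiply.

\begin{theorem}\label{thm:lower}
Let $n$ be sufficiently large and $n^{-1/5}\le\eps\le1/3000$. Suppose that a randomized algorithm makes at most $2^{n^{1/20}}$ queries and finds an $\eps$-minimizer of every submodular $f:2^{[n]}\to[0,1]$ with probability at least $1/2$. Then its number of rounds is
$$\Omega\left(\frac{\log n}{\eps\,\log(\eps^{-1}\log n)}\right).$$
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:lower} exclude both alternatives proposed in \cite{CCK21}. For fixed $\eps$ there is no lower bound of the form $n^{c}$, even against deterministic algorithms. Yet for small $\eps$ the number of rounds must grow with $n$. We do not obtain polylogarithmic rounds and polynomial queries at the same time, and our upper and lower bounds differ in the exponent of $\eps$.

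\subsection{AI usage statement}

The results and the text of this paper were produced by an AI system. The proofs have not been checked by a human referee or a proof assistant.

\subsection{Organization of the paper}

Section~\ref{sec:outline} explains the method and states the main lemmas. Section~\ref{sec:exact} derives the consequence for exact minimization. The proofs are in Section~\ref{sec:proofs}, apart from some standard facts proved in Appendix~\ref{app:known}.

\section{Outline of the Approach}\label{sec:outline}

We minimize the Lov\'asz extension $\hf$ over the unit cube. One round yields a subgradient of $\hf$, but that subgradient may be supported on very few coordinates, and first-order methods can then be slow. For example, if $f(S)=\min\{|S|,1\}$ then $\hf(x)=\max_ix_i$, and the greedy subgradient names a single element. Adding noise to $x$ spreads the subgradient out. We need noise that does this for every $f$ and takes few values.

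\subsection{Overview of the Technique}

\paragraph{Low-dimensional noise.}
The Lov\'asz extension is submodular on $\R^n$, so its Gaussian expectation is monotone in the pairwise covariances. Following \cite{AUV26}, we replace $n$ independent Gaussians by the projections of one Gaussian vector onto $n$ near-orthogonal directions. Correlations of at most $\rho$ can be achieved in dimension $O(\rho^{-2}\log n)$. After discretization, the noise takes $n^{\tilde O(\rho^{-2})}$ values. Related uses of low-dimensional Gaussians appear in \cite{Meka15,CHLT19}.

\paragraph{Why one perturbation is crude.}
The replacement changes function values by a small fraction of the \emph{range} of the noise, which is about $\sqrt{\log n}$ standard deviations. The gradient of the ideally smoothed function can already change substantially over $1/\sqrt{\log n}$ standard deviations. So for constant $\rho$, the error is too large for the perturbed function to inherit smoothness. We therefore add several independent perturbations, each repairing the function left by the previous ones.

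\paragraph{Spreading the subgradients.}
For Theorem~\ref{thm:main} we track a property weaker than smoothness. In each small box, all subgradients should be bounded coordinate-wise, up to a small excess, by one vector of total weight $\alpha$. An adaptive subgradient method then solves the box in about $\alpha^2$ rounds. Initially $\alpha=n$. Once the property holds, Gaussian tails beyond $O(\sqrt{\log\alpha})$ are irrelevant and can be clipped. A perturbation with constant $\rho$ then reduces $\alpha$ to $\sqrt\alpha$.

\paragraph{Shrinking the error.}
For Theorem~\ref{thm:small-error} we take $\rho=1/\poly(\log n)$. The error of a perturbation is proportional to how far the current function is from affine at that scale. Hence successive perturbations reduce the error geometrically, and $O(\log(1/\eps))$ of them suffice.

\subsection{The Lov\'asz extension and Gaussian comparison}

Given $a\in\R^n$, sort the elements by decreasing $a_i$, breaking ties by index. Let $w_i(a)$ be the marginal value of $i$ with respect to the elements that precede it. The Lov\'asz extension is $\hf(a)=\langle w(a),a\rangle$. It is convex and submodular, and $w(a)$ is a subgradient at $a$. Its minimum over $[0,1]^n$ is $\min f-f(\emptyset)$. For $x\in[0,1]^n$, some prefix $S$ of the sorted order satisfies $f(S)-f(\emptyset)\le\hf(x)$. See \cite{Lovasz83,Bach13} for these facts. Thus a point within $\eps$ of the minimum of $\hf$ on the cube yields an $\eps$-minimizer in one more round.

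For a random vector $N$ with $\E\ninf N<\infty$, we call
$$g(x)=\E[\hf(x+N)]$$
a \emph{smoothing} of $\hf$, and we always equip it with the vector field $y(x)=\E[w(x+N)]$. If $N$ takes $Q$ values, then $y(x)$ can be computed with $(n+1)Q$ queries in one round. If $N'$ is independent of $N$, then $\E[g(\cdot+N')]$ is again a smoothing.

\begin{lemma}\label{lem:basic}
Every smoothing $g$ is convex and submodular, and $y(x)$ is a subgradient at $x$. Moreover:
\begin{enumerate}
\item[(a)] $\ninf{y(x)}\le1$ and $\|y(x)\|_1\le2$. In particular, $g$ is $2$-Lipschitz in $\ell_\infty$.
\item[(b)] If $\ninf{x'-x}\le r$, then $y_i(x-2re_i)\le y_i(x')\le y_i(x+2re_i)$ for every $i$.
\end{enumerate}
\end{lemma}

We use the following form of M\"uller's comparison theorem \cite{Muller01}.

\begin{theorem}\label{thm:comparison}
Let $X,X'$ be centered Gaussian vectors in $\R^n$ with equal variances and $\Cov[X_i,X_k]\le\Cov[X'_i,X'_k]$ for all $i\ne k$. Then $\E[\psi(X)]\ge\E[\psi(X')]$ for every Lipschitz submodular $\psi:\R^n\to\R$.
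\end{theorem}

From now on, $G$ is a standard Gaussian vector in $\R^n$, $G_0$ is an independent standard Gaussian scalar, and $\lambda=2\sqrt{\ln(2n)}$. The next lemma adapts the construction of \cite{AUV26}.

\begin{lemma}\label{lem:noise}
For $\rho,\gamma\in(0,\frac12]$, there are jointly distributed random vectors $G',\tilde G\in\R^n$ such that:
\begin{enumerate}
\item[(a)] $\tilde G$ takes at most $n^{O(\rho^{-2}\log(1/\gamma))}$ values, and $\E\ninf{\tilde G-G'}\le\gamma\lambda$.
\item[(b)] For every Lipschitz submodular $\psi$,
$$\E[\psi(G)]\ \ge\ \E[\psi(G')]\ \ge\ \E\big[\psi\big(\sqrt{1-\rho}\,G+\sqrt\rho\,G_0\1\big)\big].$$
\end{enumerate}
\end{lemma}

\subsection{Repeated smoothing at decreasing scales}

Say that a smoothing $g$ is \emph{$(r,\alpha,m)$-dominated} if for every $x\in\R^n$ there is $d\in\R^n_{\ge0}$ with $\|d\|_1\le\alpha$ such that
$$\sum_i\big(|y_i(x')|-d_i\big)_+\le m\qquad\text{whenever }\ninf{x'-x}\le r.$$
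The algorithm never needs to know $d$. By Lemma~\ref{lem:basic}(a), $\hf$ itself is $(r,n,0)$-dominated for every $r$. The following lemma is the main step towards Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:spread}
Let $\alpha\ge256$, $r>0$ and $\xi\in(0,1)$. There is a random vector $N$, depending only on $n,\alpha,r,\xi$, with the following properties. It satisfies $\ninf N\le r/2$ and takes at most
$$n^{O\left(\xi^{-4}\log\left(2+\frac{\log n}{\xi\log\alpha}\right)\right)}$$
values. If a smoothing $g$ is $(r,\alpha,m)$-dominated, then $\E[g(\cdot+N)]$ is $(r/128,\sqrt\alpha,m+\xi)$-dominated.
\end{lemma}

Dominated functions are minimized by running AdaGrad \cite{DHS11} in a sequence of small boxes. The outer loop is the familiar one from ball-oracle methods; see \cite{CJJ20}.

\begin{lemma}\label{lem:solve}
Let $r\in(0,1]$, $\alpha\ge1$ and $m\in(0,\frac12)$. If $g$ is $(r,\alpha,m)$-dominated, then $O(\alpha^2m^{-2}r^{-1}\log(1/m))$ evaluations of $y$ suffice to find deterministically $x\in[0,1]^n$ with $g(x)\le\min_{[0,1]^n}g+7m$.
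\end{lemma}

For Theorem~\ref{thm:small-error} we use inexact smoothness in the sense of \cite{DGN14}. Say that $g$ is \emph{$(\kappa,\omega)$-smooth} if
$$g(x+u)\le g(x)+\langle y(x),u\rangle+\kappa\ninf u^2+\omega\qquad\text{for all }x,u\in\R^n.$$

\begin{lemma}\label{lem:shrink}
Let $\kappa,\omega>0$ and $\beta\in(0,\frac12]$. There is a random vector $N$, depending only on $n,\kappa,\omega,\beta$ and taking at most
$$n^{O\left(\beta^{-2}\log\frac{1}{\beta\min\{1,\kappa\omega\}}\right)}$$
values, with the following property. If a smoothing $g$ is $(\kappa,\omega)$-smooth, then $h=\E[g(\cdot+N)]$ is $(10\lambda^2\kappa,\beta\omega)$-smooth, and $|h-g|\le3\omega$ everywhere.
\end{lemma}

\section{Exact minimization of integer-valued functions}\label{sec:exact}

Suppose that $f$ takes values in $\{-M,\dots,M\}$. Any $\frac1{3M}$-minimizer of $(f+M)/(2M)$ is an exact minimizer of $f$. Theorem~\ref{thm:small-error} therefore gives the following.

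\begin{corollary}
For every fixed $\delta\in(0,1)$, a submodular function $f:2^{[n]}\to\{-M,\dots,M\}$ can be minimized deterministically in $O(M^{2+\delta}\log n)$ rounds, with $\exp(\poly\log(nM))$ queries.
\end{corollary}

The number of rounds is sublinear for all $M\le n^{0.49}$. In comparison, the deterministic two-round algorithm of \cite{CGJS23} makes $n^{O(M)}$ queries, which is more than quasi-polynomial as soon as $M$ is super-polylogarithmic. The randomized algorithm of \cite{CGJS23} makes polynomially many queries and takes $\tilde O(n^{1/3}M^{2/3})$ rounds. Our bound on rounds is smaller for $M\le n^{0.24}$.

The noise in both of our algorithms is universal: it is fixed before the first query and depends only on $n$ and the accuracy parameters. The answers influence only the point at which the next subgradient is evaluated.

\section{Proofs of the main results}\label{sec:proofs}

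We begin with a standard estimate. Call a real random variable $X$ \emph{$1$-subgaussian} if $\E[e^{tX}]\le e^{t^2/2}$ for all $t$. Such a variable satisfies $\E[e^{X^2/4}]\le\sqrt2$. By Jensen's inequality, any vector $X\in\R^n$ with $1$-subgaussian coordinates, independent or not, therefore satisfies
\begin{equation}\label{eq:max}
\E\ninf X^2\le4\ln(\sqrt2\,n)\le\lambda^2.
\end{equation}

\subsection{Construction of the noise}

\begin{proof}[Proof of Lemma~\ref{lem:noise}]
Choose unit vectors $u_1,\dots,u_n\in\R^{k-1}$, where $k=O(\rho^{-2}\log n)$, with pairwise inner products at most $\rho/2$ in absolute value. Normalized random sign vectors have this property with positive probability, by Hoeffding's inequality and a union bound. The unit vectors
$$v_i=\frac{(u_i,\sqrt{\rho/2})}{\sqrt{1+\rho/2}}\in\R^k$$
then have pairwise inner products in $[0,\rho]$. Let $Z$ be a standard Gaussian vector in $\R^k$, and put $G'_i=\langle v_i,Z\rangle$. The three vectors in (b) have unit variances, and their off-diagonal covariances are respectively $0$, in $[0,\rho]$, and $\rho$. So (b) follows from Theorem~\ref{thm:comparison}.

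Let $Y$ be the point of $\gamma\mathbb Z^k$ nearest to $Z$. Define $\tilde G_i=\langle v_i,Y\rangle$ if $\|Z\|_2^2\le4k/\gamma^2$, and $\tilde G=0$ otherwise. The coordinates of $Z-Y$ are independent, symmetric and bounded by $\gamma/2$. Hence each $\frac2\gamma\langle v_i,Z-Y\rangle$ is $1$-subgaussian. The event $\|Z\|_2^2>4k/\gamma^2$ has probability at most $\gamma^2/4$, by Markov's inequality. Using \eqref{eq:max} and Cauchy--Schwarz, we get
$$\E\ninf{\tilde G-G'}\le\frac\gamma2\lambda+\sqrt{\gamma^2/4}\cdot\lambda=\gamma\lambda.$$
When $\|Z\|_2^2\le4k/\gamma^2$, the integer vector $Y/\gamma$ has $\ell_1$-norm at most $B=\lfloor3k/\gamma^2\rfloor$. There are at most $2^k\binom{B+k}{k}\le(2e(1+3/\gamma^2))^k$ such vectors, which proves (a).
\end{proof}

\subsection{Spreading the subgradients}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
Set
$$\Lambda=2\sqrt{\ln\alpha},\qquad\tau=\tfrac18\sqrt{\ln\alpha},\qquad s=\frac r{2\Lambda},\qquad r'=\frac{s\tau}2=\frac r{64}.$$
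Let $\theta(t)=s\cdot\max\{-\Lambda,\min\{t,\Lambda\}\}$, applied coordinate-wise to vectors. We will take $N=\theta(\tilde G)$, with $\tilde G$ from Lemma~\ref{lem:noise}; then $\ninf N\le r/2$. We first study the ideal noise $U=\theta(G)$. Write
$$\bar h(x)=\E[g(x+U)],\qquad \bar y(x)=\E[y(x+U)].$$

\emph{Step 1: $\bar h$ is $(r',\sqrt\alpha,m)$-dominated.}
Fix $x$, and let $d$ be the vector that witnesses the domination of $g$ at $x$. Define
$$\psi_i^+=\min\{(y_i)_+,d_i\},\qquad\psi_i^-=\min\{(-y_i)_+,d_i\},$$
so that $|y_i|=\psi_i^++\psi_i^-+(|y_i|-d_i)_+$. Let $\ninf{x'-x}\le r'$. By Lemma~\ref{lem:basic}(b),
$$\psi_i^+(x'+U)\le\psi_i^+(x+U+2r'e_i).$$
We split according to whether $|G_i|\le\Lambda-\tau$. The complementary event has probability at most $2e^{-(\Lambda-\tau)^2/2}\le2/\alpha$, and there we use $\psi_i^+\le d_i$. If $|G_i|\le\Lambda-\tau$, then $U+2r'e_i=\theta(G+\tau e_i)$ and $|G_i+\tau|\le\Lambda$. On $[-\Lambda,\Lambda]$, the density of $G_i+\tau$ is at most $e^{\tau\Lambda}=\alpha^{1/4}$ times that of $G_i$. Since $G_i$ is independent of the other coordinates,
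$$\E[\psi_i^+(x'+U)]\le\frac{2d_i}\alpha+\alpha^{1/4}\,\E[\psi_i^+(x+U)].$$
The same bound holds for $\psi_i^-$, using a shift by $-2r'e_i$. Therefore
$$|\bar y_i(x')|\le d_i'+\E\big[(|y_i(x'+U)|-d_i)_+\big],\qquad\text{where }\ d'_i=\frac{4d_i}\alpha+\alpha^{1/4}\,\E|y_i(x+U)|.$$
The vector $d'$ does not depend on $x'$, and $\|d'\|_1\le4+2\alpha^{1/4}\le\sqrt\alpha$. Also, $x'+U$ is always within distance $r$ of $x$. Summing over $i$ gives
\begin{equation}\label{eq:ideal}
\sum_i\big(|\bar y_i(x')|-d'_i\big)_+\le m\qquad\text{whenever }\ninf{x'-x}\le r'.
\end{equation}

\emph{Step 2: the function $h=\E[g(\cdot+N)]$ is uniformly close to $\bar h$.}
Since $\theta$ is non-decreasing, the map $z\mapsto g(x+\theta(z))$ is submodular. It is also $2s$-Lipschitz in $\ell_\infty$. For all real $t$ and $t_0$,
$$\big|\theta(\sqrt{1-\rho}\,t+\sqrt\rho\,t_0)-\theta(t)\big|\le s\sqrt\rho\,|t_0|+s\Lambda(1-\sqrt{1-\rho})\le\tfrac r2\big(\sqrt\rho\,|t_0|+\rho\big).$$
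So for this map, the two outer expectations in Lemma~\ref{lem:noise}(b) differ by at most $2r\sqrt\rho$. The middle one lies between them. Together with Lemma~\ref{lem:noise}(a), this gives
$$|h-\bar h|\le\Delta:=2r\sqrt\rho+2s\gamma\lambda\qquad\text{everywhere}.$$
Choose $\rho=(\xi/1024)^2$ and $\gamma=\min\{\frac12,\frac{\xi\Lambda}{512\lambda}\}$. Then $\Delta\le\xi r/256$, and $N$ takes at most the stated number of values.

\emph{Step 3: domination passes to $h$.}
Let $\ninf{x'-x}\le r'/2$, and let $\tilde y=\E[y(x'+N)]$ be the subgradient of $h$ at $x'$. Let $A=\{i:|\tilde y_i|>d'_i\}$. Define $u_i=\frac{r'}2\sign(\tilde y_i)$ for $i\in A$, and $u_i=0$ otherwise. By the convexity of $h$ and $\bar h$, and by \eqref{eq:ideal} applied at $x'+u$,
\begin{align*}
\frac{r'}2\sum_{i\in A}|\tilde y_i|&\le h(x'+u)-h(x')\le\bar h(x'+u)-\bar h(x')+2\Delta\\
&\le\langle\bar y(x'+u),u\rangle+2\Delta\le\frac{r'}2\Big(\sum_{i\in A}d'_i+m\Big)+2\Delta.
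\end{align*}
Hence $\sum_i(|\tilde y_i|-d'_i)_+\le m+4\Delta/r'\le m+\xi$. As $r'/2=r/128$, the lemma follows.
\end{proof}

We need the regret bound for coordinate-wise AdaGrad, which is proved in the appendix.

\begin{lemma}[\cite{DHS11}]\label{lem:adagrad}
Let $\mathcal B$ be a box with sides of length at most $D$. There is a deterministic rule that chooses $x_t\in\mathcal B$ from $y_1,\dots,y_{t-1}\in\R^n$ such that, for all $u\in\mathcal B$,
$$\sum_{t=1}^T\langle y_t,x_t-u\rangle\le\frac32D\sum_i\Big(\sum_{t=1}^Ty_{t,i}^2\Big)^{1/2}.$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:solve}]
Start from $x=0$ and repeat the following phase. Let $\mathcal B$ consist of the points of the cube within $\ell_\infty$-distance $r$ of $x$. Run the rule of Lemma~\ref{lem:adagrad} on $\mathcal B$ for $T=\lceil\alpha^2/m^2\rceil$ steps with $y_t=y(x_t)$. Then replace $x$ by the average $\bar x$ of $x_1,\dots,x_T$.

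Let $d$ witness domination at $x$. The triangle inequality in $\R^T$ gives
$$\Big(\sum_ty_{t,i}^2\Big)^{1/2}\le\sqrt T\,d_i+\sum_t(|y_{t,i}|-d_i)_+.$$
Summing over $i$ and using convexity and $D=2r$, we obtain
$$g(\bar x)-\min_{\mathcal B}g\le3r\big(\alpha/\sqrt T+m\big)\le6rm.$$
Let $x^*$ minimize $g$ on the cube. Since $x+r(x^*-x)\in\mathcal B$,
$$g(\bar x)-g(x^*)\le(1-r)\big(g(x)-g(x^*)\big)+6rm.$$
The initial gap is at most $2$. After $\lceil r^{-1}\ln(2/m)\rceil$ phases it is at most $7m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eps'=\eps/11$ and $\xi=\eps'/(j+1)$. For $0\le i\le j+1$, put
$$r_i=128^{-i}\eps',\qquad\alpha_i=\max\{n^{2^{-i}},256\}.$$
The function $g_0=\hf$ is $(r_0,\alpha_0,0)$-dominated. Applying Lemma~\ref{lem:spread} repeatedly, with independent noise each time, gives smoothings $g_i$ that are $(r_i,\alpha_i,i\xi)$-dominated. Let $g=g_{j+1}$.

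The total noise has $\ell_\infty$-norm at most $\sum_ir_i/2\le\eps'$, so $|g-\hf|\le2\eps'$. Lemma~\ref{lem:solve}, with $m=\eps'$, finds a point within $7\eps'$ of the minimum of $g$ on the cube. That point is within $11\eps'=\eps$ of the minimum of $\hf$. Since $\alpha_{j+1}^2=O(n^{2^{-j}})$, the number of rounds is $O(128^jn^{2^{-j}}\eps^{-3}\log(1/\eps))$.

For $i\le j$ we have $\log n/\log\alpha_i\le2^j$. Each of the $j+1$ noise vectors therefore takes $n^{O((j/\eps)^5)}$ values, and their sum takes $n^{O((j/\eps)^6)}$ values. This gives the bound on queries.
\end{proof}

\subsection{Shrinking the error}

\begin{proof}[Proof of Lemma~\ref{lem:shrink}]
Let $s=\sqrt{\omega/\kappa}/\lambda$ and $\bar h(x)=\E[g(x+sG)]$. Fix $x$ and consider $\varphi(t)=\E[g(x+tG)]$. This function is convex, and $\varphi(t)\ge\varphi(0)=g(x)$ by Jensen's inequality. The hypothesis on $g$ and \eqref{eq:max} give $\varphi(t)\le\varphi(0)+\kappa\lambda^2t^2+\omega$. Consequently,
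\begin{equation}\label{eq:phi}
0\le\varphi(s)-\varphi(0)\le2\omega,\qquad0\le s\varphi'(s)\le\varphi(2s)-\varphi(s)\le5\omega.
\end{equation}

The function $\bar h$ is infinitely differentiable, convex and submodular. Its Hessian $H$ at $x$ is thus positive semidefinite, with nonpositive off-diagonal entries. The heat equation gives $\varphi'(s)=s\tr H$, so $\tr H\le5\omega/s^2=5\lambda^2\kappa$ by \eqref{eq:phi}. Splitting $u=u^+-u^-$ into its positive and negative parts, we get
$$u^\top Hu\le2(u^+)^\top Hu^++2(u^-)^\top Hu^-\le2\sum_iH_{ii}u_i^2\le10\lambda^2\kappa\ninf u^2.$$
This holds at every $x$, and hence
\begin{equation}\label{eq:second}
\bar h(x+u)+\bar h(x-u)-2\bar h(x)\le10\lambda^2\kappa\ninf u^2.
\end{equation}

Now apply Lemma~\ref{lem:noise} with $\rho=\beta/28$ and $\gamma=\rho\min\{1,\sqrt{\kappa\omega}\}$, and let $N=s\tilde G$. Using part (b), then Jensen's inequality over $G_0$, and then the convexity of $\varphi$ with \eqref{eq:phi},
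$$\varphi(s)\ge\E[g(x+sG')]\ge\varphi(s\sqrt{1-\rho})\ge\varphi(s)-\rho s\varphi'(s)\ge\varphi(s)-5\rho\omega.$$
By part (a), replacing $G'$ with $\tilde G$ changes the expectation by at most $2s\gamma\lambda\le2\rho\omega$. Thus $|h-\bar h|\le7\rho\omega=\beta\omega/4$ everywhere. With \eqref{eq:phi}, this shows $|h-g|\le3\omega$.

Finally, let $\tilde y$ be the subgradient of $h$ at $x$. Then $-\langle\tilde y,u\rangle\le h(x-u)-h(x)$, and \eqref{eq:second} yields
$$h(x+u)-h(x)-\langle\tilde y,u\rangle\le h(x+u)+h(x-u)-2h(x)\le10\lambda^2\kappa\ninf u^2+\beta\omega.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small-error}]
Let $\eps'=\eps/15$, $K=10\lambda^2$ and $\beta=K^{-1-4/\delta}$. By Lemma~\ref{lem:basic}(a),
$$\hf(x+u)-\hf(x)-\langle w(x),u\rangle\le4\ninf u\le\frac4{\eps'}\ninf u^2+\eps'.$$
So $\hf$ is $(4/\eps',\eps')$-smooth. After $i$ applications of Lemma~\ref{lem:shrink}, we have a smoothing $g_i$ that is $(\kappa_i,\omega_i)$-smooth, where
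$$\kappa_i=4K^i/\eps',\qquad\omega_i=\beta^i\eps',\qquad|g_i-\hf|\le3\eps'(1+\beta+\beta^2+\cdots)\le6\eps'.$$
Stop at the first $j$ for which $\kappa_j\omega_j=4K^{-4j/\delta}$ is at most $\eps'^2$. By minimality, $K^j\le K(2/\eps')^{\delta/2}$, and in particular $j=O(\log(2/\eps))$.

Run the Frank--Wolfe method \cite{FW56} on $g=g_j$ with step size $\eta=\eps'/\kappa_j$. That is, replace $x$ by $x+\eta(v-x)$, where $v$ minimizes $\langle y(x),v\rangle$ over the cube. By convexity and smoothness, the optimality gap $\Gamma$ becomes at most
$$(1-\eta)\Gamma+\kappa_j\eta^2+\omega_j\le(1-\eta)\Gamma+2\eta\eps'.$$
After $\lceil\eta^{-1}\ln(2/\eps')\rceil=O(\eps^{-2-\delta}\log n)$ steps, the gap is at most $3\eps'$. The resulting point is within $3\eps'+12\eps'=\eps$ of the minimum of $\hf$.

For $i<j$ we have $\kappa_i\omega_i>\eps'^2$. Each of the $j$ noise vectors therefore takes at most $\exp(O((\log n)^{4+8/\delta}\log(2/\eps)))$ values. Multiplying these bounds gives the bound on queries.
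\end{proof}

\subsection{The lower bound}

As in \cite{BS20,CCK21}, we hide a random partition whose parts can only be discovered in order. Each part is linked to the next $J$ parts. The links act at geometrically spaced densities, in the spirit of \cite{BS18}, so that a nearer part masks the farther ones. The links from a part together contribute only $O(1)$ to the range, yet cutting the chain early costs about $J$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For a sufficiently large absolute constant $C$, let
$$J=\Big\lfloor\frac{0.9\ln n}{\ln(C\eps^{-1}\ln n)}\Big\rfloor-2,\qquad L=\Big\lfloor\frac J{700\eps}\Big\rfloor,\qquad W=100L.$$
The assumptions on $\eps$ and $n$ ensure that $J\ge2$, $L\ge4J$ and $(CW)^{J+2}\le n^{0.9}$. We show that $L-J$ rounds do not suffice. Since $L-J=\Omega(J/\eps)$, this proves the theorem.

\emph{The function.}
Put $\mu=1/(100W)$ and $\nu_j=10(12/\mu)^{J-j}$ for $j\in[J]$. Choose a uniformly random partition of $W\lfloor n/W\rfloor$ fixed elements into equal layers $P_1,\dots,P_W$. The remaining elements play no role. For a set $S$, let $a_l=|S\cap P_l|/|P_l|$ and $t_l=1-a_l$.

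We use auxiliary bits $b_{l,j}$ and $h_j$, for $l\in[W]$ and $j\in[J]$. We call $(l,j)$ a \emph{node}, and say it is \emph{on} if $b_{l,j}=1$. A configuration $(b,h)$ is \emph{feasible} if
\begin{equation}\label{eq:feasible}
b_{l+j-1,\,j}\ge b_{l,1}\qquad\text{whenever }l+j-1\le L.
\end{equation}
Let $c_{l,1}=1$ for $l\le J$, let $c_{l,1}=a_{l-1}$ for $l>J$, and let $c_{l,j}=2\mu$ for $j\ge2$. Define $F(S)$ to be the minimum, over feasible configurations, of the cost
$$\frac{2J}W\sum_la_l+\sum_{l,j}\Big(\nu_jt_l\,b_{l,j}+c_{l,j}(1-b_{l,j})+\mu\,|b_{l,j}-h_j|\Big).$$
View $S$ as a vector of bits. The cost is then a modular function plus a nonnegative combination of terms $z(1-z')$ in pairs of bits, so it is jointly submodular in $(S,b,h)$. Feasible configurations are closed under coordinate-wise maximum and minimum. Minimizing over them therefore leaves $F$ submodular. The all-zero configuration shows that $0\le F\le2W$, and our instance is $f=F/(2W)$.

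For $S=P_1\cup\dots\cup P_L$, switch on exactly the nodes with $l\le L$, and set $h=0$. This gives
\begin{equation}\label{eq:opt}
\min F\le\frac{2JL}W+1+3\mu WJ=1+0.05J.
\end{equation}

\emph{Balanced sets.}
For $0\le r\le L-J$, let $H_r$ be the interval of layers $[p,q]=[J+r,W-r]$. It contains $L$, and $q-p\ge0.98W$. Let $\bar t$ be the average of $t_l$ over $H_r$, and let $\zeta=\mu/50$. Call $S$ \emph{$r$-balanced} if
$$|t_l-\bar t|\le\zeta\max\{\bar t,1/\nu_1\}\qquad\text{for all }l\in H_r.$$
Call the nodes $(l,j)$ with $p<l\le q$ \emph{inner}.

\begin{claim}\label{claim:value}
If $S$ is $r$-balanced, then $F(S)\ge0.9J$.
\end{claim}
\begin{proof}
If $a_L\ge0.9$, then $\bar t\le0.2$, and the first term of the cost already exceeds $0.9J$. Otherwise, let $l^*\le L$ be the least index with $l^*\ge J$ and $a_{l^*}<0.9$. Consider the $J$ nodes $(l,1)$ with $l^*-J<l\le l^*$. If such a node is off, it pays $c_{l,1}\ge0.9$. If it is on, then \eqref{eq:feasible} forces $(l^*,j)$ to be on for $j=l^*-l+1$, and that node pays $\nu_jt_{l^*}\ge1$. These $J$ payments are distinct terms of the cost.
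\end{proof}

\begin{claim}\label{claim:hide}
If $S$ is $r$-balanced, then every optimal configuration has $b_{l,j}=h_j$ for all inner nodes.
\end{claim}
\begin{proof}
Let $j^*$ be the least $j$ with $\nu_j\bar t\le10$; it exists because $\nu_J=10$. For $l\in H_r$ we have $|\nu_jt_l-\nu_j\bar t|\le\zeta\max\{\nu_j\bar t,1\}$. Fix an optimal configuration. Each $h_j$ must agree with any strict majority of the bits $b_{\cdot,j}$, and inner nodes form such a majority.

Suppose $j<j^*$ and $l\in H_r$, so that $\nu_jt_l>9$. If $(l,j)$ were on, we could switch it off, together with $(l-j+1,1)$ if that node exists. This preserves feasibility, saves more than $9$, and costs at most $2+2\mu$. So all these nodes are off, and $h_j=0$.

Suppose $j>j^*$ and $l\in H_r$, so that $\nu_jt_l<11\mu/12$. Switching $(l,j)$ on is always feasible, and changes the cost by at most $\nu_jt_l-2\mu+\mu<0$. So all these nodes are on, and $h_j=1$.

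It remains to treat $j=j^*$. First, the inner nodes of this type can be reset arbitrarily without violating \eqref{eq:feasible}. If $j^*=1$, the other nodes that they could force are already on. If $j^*\ge2$, a node forcing the inner node $(l,j^*)$ would also force $(l-1,j^*-1)$, which is off.

Let $\pi_l=c_{l,j^*}-\nu_{j^*}t_l$ be the saving from having $(l,j^*)$ on, ignoring the term involving $h_{j^*}$. Over inner nodes, the values $\pi_l$ differ by at most $22\zeta\le\mu/2$. Suppose that $h_{j^*}=1$ while some inner node $(l,j^*)$ is off. Optimality gives $\pi_l\le-\mu$, so $\pi_{l'}\le-\mu/2$ for all inner $l'$. Set $h_{j^*}=0$ and switch off all inner nodes of type $j^*$. Each inner node of this type saves at least $\mu/2$, and each other node of this type loses at most $\mu$. The total change is at most $-0.49W\mu+0.02W\mu<0$, a contradiction. The case where $h_{j^*}=0$ and some inner node is on is symmetric.
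\end{proof}

\emph{Revealing the layers.}
Let $F_r(S)$ be the minimum cost over feasible configurations in which $b_{l,j}=h_j$ for all inner nodes. In such a configuration, the layers strictly between $p$ and $q$ enter the cost only through $\sum_{p<l<q}a_l$. Thus $F_r$ is determined by the layers $P_l$ with $l\le p$ or $l\ge q$. By Claim~\ref{claim:hide}, $F_r(S)=F(S)$ for every $r$-balanced $S$.

Fix the random bits of an algorithm that uses $R\le L-J$ rounds and $Q\le2^{n^{1/20}}$ queries. Simulate it, answering round $r+1$ according to $F_r/(2W)$. In the simulation, the queries of round $r+1$ depend only on the layers outside $H_r$. The same holds for the output, with $r=R$. Conditioned on those layers, the layers in $H_r$ form a uniformly random partition of their union. By the Chernoff bound for sampling without replacement, each of these $Q+1$ sets fails to be balanced, for its own $r$, with probability at most
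$$2W\exp\Big(-\frac{\zeta^2\lfloor n/W\rfloor}{3\nu_1}\Big)\le2W\exp\Big(-\frac n{(CW)^{J+2}}\Big)\le2We^{-n^{0.1}}.$$
So with probability $1-o(1)$ they are all balanced, and the simulation coincides with the true execution. By Claim~\ref{claim:value} and \eqref{eq:opt}, the output $S$ then satisfies
$$f(S)-\min f\ge\frac{0.85J-1}{2W}\ge\frac J{6W}>\eps.$$
Averaging over the random bits, there is a partition on which the algorithm succeeds with probability $o(1)$.
\end{proof}

\appendix

\section{Proofs of some standard facts}\label{app:known}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
All the assertions are preserved by translation and averaging, so it suffices to treat $g=\hf$ and $y=w$. Convexity, submodularity and the subgradient property were cited in Section~\ref{sec:outline}.

For (a), each $w_i$ is a difference of two numbers in $[0,1]$. Let $P=\{i:w_i>0\}$. Submodularity gives $\sum_{i\in P}w_i\le f(P)-f(\emptyset)$, while $\sum_iw_i=f([n])-f(\emptyset)$. Hence $\|w\|_1\le2f(P)-f(\emptyset)-f([n])\le2$.

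For (b), put $a=x+2re_i$. Then $a_k-a_i\le x'_k-x'_i$ for every $k\ne i$. So every predecessor of $i$ in the order of $a$ is also a predecessor in the order of $x'$, and $w_i(a)\ge w_i(x')$ by diminishing returns. The other inequality is symmetric.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:adagrad}]
Treat each coordinate separately, and drop the index $i$. Let $\sigma_t=(y_1^2+\dots+y_t^2)^{1/2}$. Steps with $\sigma_t=0$ contribute nothing and leave $x_t$ unchanged. Otherwise, let $x_{t+1}$ be the projection of $x_t-Dy_t/\sigma_t$ onto the allowed interval. Projection does not increase the distance to $u$, so
$$y_t(x_t-u)\le\frac{\sigma_t}{2D}\big((x_t-u)^2-(x_{t+1}-u)^2\big)+\frac{Dy_t^2}{2\sigma_t}.$$
Since $\sigma_t$ is non-decreasing and $|x_t-u|\le D$, the first terms sum to at most $D\sigma_T/2$. Since $y_t^2/\sigma_t\le2(\sigma_t-\sigma_{t-1})$, the second terms sum to at most $D\sigma_T$.
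\end{proof}

\end{document}
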